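\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\SG}{\mathcal{SG}}
\newcommand{\AG}{\mathcal{AG}}
\newcommand{\FF}{\mathcal{FF}}

\begin{document}
\title{Asymptotic dimension and the sphere graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the sphere graph of the double of a handlebody of genus $g$
has asymptotic dimension at most $2g-2$, and that the free factor graph
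has asymptotic dimension at most $2g-3$. For the sphere graph relative to a
decomposition $A_1*\cdots*A_k*F_h$ of the free group, and for all of its
electrifications along uniformly quasi-convex sets, we obtain the bound
$2h+k-2$. If $h=0$, the asymptotic dimension of the relative sphere graph
equals $k-2$.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{asymptotic dimension} $\asdim(X)$ of a metric space $X$ is the
least $N$ such that, for each $R>0$, some uniformly bounded cover of $X$
has at most $N+1$ members meeting any given set of diameter at most $R$.

Bell and Fujiwara \cite{BF08} proved that this number is finite for curve
graphs. For a surface of genus $\gamma$ with $b\geq1$ punctures, Bestvina and
Bromberg \cite{BB19} obtained the bound $4\gamma+b-3$. This is within one
of the virtual cohomological dimension of the mapping class group, and it
is attained in genus zero. For the disk graph of a handlebody $H$ of genus
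$g\geq2$, Hamenst\"adt \cite{H19} found a bound which is quadratic in $g$
by adding up the contributions of the levels of a hierarchy of
electrifications. See \cite{FS24} for quadratic bounds for arc graphs and
further disk graphs.

Our goal is to prove the counterpart of the theorem of Bestvina and
Bromberg for the double $M$ of $H$. The fundamental group of $M$ is the
free group $F$ of rank $g$. The vertices of the \emph{sphere graph} $\SG$
are the isotopy classes of essential embedded spheres in $M$, and edges
record disjointness. This is the free splitting graph of $F$. It is
hyperbolic \cite{HM13}, and so is the \emph{free factor graph} $\FF$
\cite{BF14}. Bounding the asymptotic dimension of these graphs is a problem
put forward in \cite{BB19} and in \cite{BHW20}. The closest published
result known to us concerns the Gromov boundary: Bestvina, Horbez and Wade
\cite{BHW20} showed that $\dim\partial\FF\leq2g-2$, with similar bounds
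for two related graphs.

\begin{theo}\label{main}
$\asdim(\SG)\leq2g-2$, and $\asdim(\FF)\leq2g-3$ for $g\geq3$.
\end{theo}

The virtual cohomological dimension of ${\rm Out}(F)$ equals $2g-3$
\cite{CV86}. The first inequality is a special case of a result on
relative sphere graphs. Let
\[F=A_1*\cdots*A_k*F_h\]
where $k\geq0$, the $A_i$ are non-trivial proper subgroups and $F_h$ has
rank $h$. Write $\A=\{A_1,\dots,A_k\}$. Let $\SG(\A)$ be the full subgraph
of $\SG$ spanned by the spheres in whose splitting every $A_i$ is elliptic.
With its own path metric, it is connected and hyperbolic \cite{HM14,Ho16}.

\begin{defi}
A \emph{coarse quotient} of a hyperbolic graph $\G$ is a hyperbolic graph
$\Q$ together with a coarsely surjective Lipschitz map $\pi:\G\to\Q$
such that, for some constant $c$,
\[d(\pi x,\pi z)+d(\pi z,\pi y)\leq d(\pi x,\pi y)+c\]
whenever $z$ lies on a geodesic from $x$ to $y$.
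\end{defi}

These are the alignment preserving maps of \cite{DT17}. Examples are $\G$
itself and its electrification along any family of uniformly quasi-convex
sets \cite{KR14}. The free factor graph, the cyclic splitting graph and
the co-surface graph are coarse quotients of $\SG$ \cite{KR14,Ma14,DT17}.

\begin{theo}\label{relative}
Every coarse quotient of $\SG(\A)$ has asymptotic dimension at most
$2h+k-2$.
\end{theo}

For $k\geq2$ this is the dimension of the spine of the relative Outer
space \cite{GuL07}. The bound is attained for every $k\geq2$.

\begin{theo}\label{exact}
If $F=A_1*\cdots*A_k$ then $\asdim(\SG(\A))=k-2$.
\end{theo}

We do not determine the exact value in general. For the sphere graph
itself we only get $g-2\leq\asdim(\SG)\leq2g-2$. We also use throughout
that a sphere is determined by a partition of $\partial F$, so the
argument does not apply to the disk graph.

Unlike \cite{H19}, we use no induction over a hierarchy. A base sphere
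cuts off disks from any other sphere. We consider the smallest of these
disks which are complicated enough to determine a geodesic from the base
sphere up to a given radius. They define vectors in a vector space over
$\mathbb Z/2$. An Euler characteristic count shows that the vectors coming
from one sphere system span a subspace of dimension at most $2h+k-2$
(Section~\ref{critical}). These subspaces label the sets of our covers
(Section~\ref{upper}). Sections~\ref{surgery} and~\ref{traces} provide the
geometric input, and Section~\ref{lower} contains the lower bound.

\section{Surgery sequences}\label{surgery}

From now on a \emph{sphere} is a vertex of $\SG$. A lift $X$ of a sphere
$x$ to the universal cover $\widetilde M$ partitions the space of ends
$\partial F$ into two non-empty open sets. We call them the \emph{sides}
of $X$, and also sides of $x$. The lift \emph{splits} a subset of
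$\partial F$ if this subset meets both sides. Two lifts \emph{cross} if
each splits both sides of the other. We use the following facts, see
\cite{Ha95}, \cite{GP09} and Section~2 of \cite{HH17}.
\begin{enumerate}
\item A sphere and its lift are determined by their sides. Two distinct
spheres are adjacent if and only if no two of their lifts cross.
Pairwise adjacent spheres can be realized disjointly. They form a
\emph{system}, which has at most $3g-3$ elements.
\item A system and a sphere $o$ can be put in \emph{normal form}: a lift
of a sphere of the system meets a lift of $o$ in a single circle if the two
cross, and they are disjoint otherwise.
\end{enumerate}
A finite family of disjoint essential spheres, with parallel copies
allowed, has a dual $F$-tree with trivial edge stabilizers. Its oriented
edges determine sides. In the quotient graph of groups,
\begin{equation}\label{euler}
\sum_v\bigl({\rm valence}(v)-2+2\rk F_v\bigr)=2g-2 .
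\end{equation}
Each summand is non-negative, and it vanishes only for a region between two
parallel spheres.

Fix a base sphere $o$ with dual tree $T_o$, and a lift $O$ with sides
$O^+,O^-$. The \emph{trace} $\tau(X)$ of a lift $X$ is the finite subtree
of $T_o$ formed by the edges which cross $X$.

We shall use Hatcher's surgery \cite{Ha95}, arranged so that the way a
sphere is cut does not depend on the other spheres present. Fix a
probability measure $\mu$ of full support on $\partial F$. For each sphere
$x$ which intersects $o$, choose among the sides of the finitely many lifts
of $x$ crossing $O$ a side $Z_x$ of least measure. Order these spheres
totally so that $\mu(Z_x)$ is non-decreasing.

Let $\Delta$ be a system in normal form, and let $x$ be the least of its
spheres which intersect $o$. The lift with side $Z_x$ cuts off a disk
from $O$ on that side. This disk is innermost. Indeed, another circle in it
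would come from a lift with a side properly contained in $Z_x$, hence of
smaller measure. Surgery of $x$ along this disk yields two spheres $x',x''$
with sides
\[Z_x\cap O^+\quad\text{and}\quad Z_x\cap O^- ,\]
and $\Delta\cup\{x',x''\}$ is a system. We call $x',x''$ the
\emph{children} of $x$. They do not depend on $\Delta$. Let $D(x)$ be the
set of \emph{descendants} of $x$, including $x$.

Thus each lift $X$ of $x$ is cut at an edge of $\tau(X)$ into two lifts
$X',X''$. By the description of the sides, \emph{the traces of $X'$ and
$X''$ are contained in $\tau(X)$ and lie strictly on different sides of
this edge}.

Let $\Sigma=\Sigma_0$ be any finite set of spheres. Obtain $\Sigma_{t+1}$
from $\Sigma_t$ by replacing the least sphere which intersects $o$ by its
children. This \emph{surgery sequence} terminates because traces shrink,
and every descendant of a sphere in $\Sigma$ occurs in it. We can follow a
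subset of some $\Sigma_t$ through the later steps. Up to repetitions, this
gives the surgery sequence of the subset. In particular, every
$x\in\Sigma$ defines systems $x_t\subset\Sigma_t$. If $x,y\in\Sigma$ are
adjacent or equal, then $x_t\cup y_t\cup x_{t+1}\cup y_{t+1}$ is a system.

For the surgery sequence of a system $\Delta$ we can also keep all parallel
copies which arise, surgering the copies of a sphere one at a time. Let
$T_t$ be the dual tree at time $t$. A single surgery is reversed by a
\emph{fold}, which equivariantly identifies two edges $X',X''$ with a
common vertex to the edge $X$. This yields simplicial equivariant maps
$T_t\to T_s$ for $s\leq t$. For $x\in\Delta$, each copy of a sphere
$e\in x_t$ which comes from $x$ determines in this way a map from the sides
of $e$ to the sides of $x$. We call it a \emph{parent map}. The parent maps
do not depend on the other spheres in $\Delta$.

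\begin{lemma}\label{order}
The edges of $T_t$ which cross $O$ form a subtree, and $T_t\to T_s$ embeds
it into the corresponding subtree of $T_s$. In particular, let
$x,y\in\Delta$, let $e\in x_t\cap y_t$, and let $\varphi,\psi$ be parent
maps from $e$ to $x,y$. If $Z\subsetneq Z'$ are sides of lifts of $e$ which
cross $O$, then $\varphi(Z)\subsetneq\psi(Z')$.
\end{lemma}
\begin{proof}
An edge between two edges crossing $O$ also crosses $O$. If $X'$ or $X''$
crosses $O$ then so does $X$. They do not both cross $O$, since their
traces are disjoint. Hence each fold is injective on the subtree. An
embedding of trees preserves the order of oriented edges.
\end{proof}

We make the above choices for every base sphere. A full subgraph $\G$ of
$\SG$ is \emph{closed under surgery} if for all $x,o\in\G$ the children of
$x$ with respect to $o$ lie in $\G$. A sphere belongs to $\SG(\A)$ if and
only if its lifts do not split the limit set of any conjugate of an $A_i$.
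Therefore $\SG(\A)$ is closed under surgery.

\emph{Until the end of Section~\ref{upper}, $\G$ is a connected full
subgraph of $\SG(\A)$ which is closed under surgery and has $\delta$-slim
triangles for an integer $\delta$.} The base sphere and all spheres we
start from lie in $\G$. Distances and closed balls $B(x,R)$ are taken in
$\G$, and paths in $\G$ may repeat vertices. No constant depends on the
base sphere.

The next lemma is a variant of the analysis of common descendants by Hilion
and Horbez \cite{HH17}, which in turn follows \cite{HM13}.

\begin{lemma}\label{merge}
There is a number $K$ such that for adjacent spheres $x,y$, if
$x_t\cap y_t=\emptyset$ then $x_t\subset B(x,K)$.
\end{lemma}
\begin{proof}
We have $x_s\cap y_s=\emptyset$ for all $s\leq t$. Colour an edge of $T_s$
red or blue according to whether it comes from $x$ or from $y$. Let $V_s$
be the set of vertices incident to edges of both colours. No red sphere is
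parallel to a blue one, so $V_s$ has at most $2g-2$ orbits by
\eqref{euler}. The ranks of the corresponding stabilizers add up to at
most $g$.

A red fold only identifies vertices which are incident to red edges, and
likewise for blue. Hence $V_{s+1}\to V_s$ is onto. If it is not injective,
then either the number of orbits drops, or this number is unchanged and a
stabilizer grows. In the second case its rank grows, since stabilizers are
free factors. So the map fails to be bijective for at most $(2g-2)(g+1)$
values of $s<t$.

Suppose that $V_u\to V_s$ is bijective, where $s\leq u$. A red fold does
not merge components of the union of the red edges. It merges blue
components only if it identifies two vertices incident to both colours.
The same holds with the colours exchanged. Thus $T_u\to T_s$ induces a
bijection on the components of each colour, and these are attached to each
other in the same pattern. Replace each red component of $T_s$ by the
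corresponding one of $T_u$, attaching it by means of the bijection
$V_u\to V_s$. The resulting $F$-tree collapses both to the red tree at time
$u$ and to the blue tree at time $s$. So no lift of a sphere in $x_u$
crosses a lift of a sphere in $y_s$.

Consequently $[0,t]$ is divided into a bounded number of intervals, on each
of which the union of the systems $x_u$ has diameter at most two.
\end{proof}

\begin{lemma}\label{common}
For each $d\geq0$ there is a number $K_d$ with the following property. In
the surgery sequence of the vertex set of a path $x^0,\dots,x^d$, if
$x^0_t\not\subset B(x^0,K_d)$ then $\bigcap_i x^i_t\neq\emptyset$.
\end{lemma}
\begin{proof}
Put $K_0=0$ and $K_d=K_{d-1}+K+2d+2$, and argue by induction. Let $s\leq t$
be the first time at which $x^0_s\not\subset B(x^0,K+2d)$. For $i\geq1$,
any sphere in $x^i_s$ is within distance $i$ of any sphere in $x^0_s$, so
$x^i_s\not\subset B(x^i,K)$. By Lemma~\ref{merge} there are spheres
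$y^i\in x^i_s\cap x^{i+1}_s$. They form a path $y^0,\dots,y^{d-1}$, and
$d(x^0,y^0)\leq K+2d+1$. At time $t$, the system coming from $y^0$ is a
subsystem of $x^0_t$ and hence lies outside $B(y^0,K_{d-1})$. Now apply the
induction hypothesis to this path.
\end{proof}

\begin{corollary}\label{ball}
Let $R\geq1$ be an integer and $d=(6g-6)R$. Suppose that the surgery
sequence of a sphere $z$ satisfies $z_t\not\subset B(z,K_d)$. Then some
$e\in z_t$ has the following property. Every sphere in $B(z,R)$ lies on a
path $z=x^0,\dots,x^d$ such that $e\in\bigcap_i x^i_u$, where $u$ is a time
in the surgery sequence of the path at which the sequence of $z$ has made
$t$ steps. In particular, $e$ is a descendant of every sphere in $B(z,R)$.
\end{corollary}
\begin{proof}
Otherwise choose for each $e\in z_t$ a sphere in $B(z,R)$ for which the
property fails. There are at most $3g-3$ of these, so a path of length $d$
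issuing from $z$ passes through all of them. This contradicts
Lemma~\ref{common}.
\end{proof}

For $\G=\SG$ the following is Theorem~1.2 of \cite{HH17}.

\begin{lemma}\label{geodesic}
There is an integer $\kappa$ such that $D(x)$ is within Hausdorff distance
$\kappa$ of every geodesic $[o,x]$.
\end{lemma}
\begin{proof}
The surgery sequence of a geodesic $[o,x]$ shows that $d(o,e)\leq d(o,x)$
for all $e\in D(x)$. Put $K'=K_{6g-6}$. If $d(o,x)>K'+1$, then the sequence
of $x$ leaves $B(x,K')$. At the first such time it contains, by
Corollary~\ref{ball} with $R=1$, a sphere $z^1$ with
$d(o,z^1)\leq d(o,x)-1$ and $d(x,z^1)\leq K'+1$. Repeating this with $z^1$,
we get descendants $x=z^0,z^1,\dots,z^m$ with $d(o,z^m)\leq K'+1$.
Then $z^0,\dots,z^m,o$ is a uniform quasi-geodesic. Every sphere in the
sequence of $x$ is within distance $K'+2$ of it.
\end{proof}

\section{Paths in the trace of a sphere}\label{traces}

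We say that a sphere \emph{contains} an embedded edge path $p\subset T_o$
if $p$ lies in the trace of one of its lifts. If a descendant of $x$
contains $p$, then so does $x$. In this section we show that suitable
paths determine the direction in which a sphere is seen from $o$. The
statement is related to the ``two over all'' theorem of Handel and Mosher
\cite{HM22}.

\begin{proposition}\label{paths}
There is an integer $L$ with the following property. Let $z$ be a vertex on
a geodesic $[o,y]$ with $d(z,y)\geq L$. Then $y$ contains a path with four
edge-disjoint subpaths $p_0,\dots,p_3$ such that for every sphere $w\in\G$
containing one of the $p_i$, every geodesic $[o,w]$ passes within distance
$\delta$ of $z$.
\end{proposition}
\begin{proof}
In this proof all surgery sequences use $y$ as the base sphere, with base
lift $Y$. Put $R=\delta+\kappa+1$, $d=(6g-6)R$ and $n=64d$. Choose
$L>K_d+2+(3g-3)n$.

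\smallskip\noindent
\emph{Step 1. There are sides $B_0\subsetneq\dots\subsetneq B_{32}$ of
lifts crossing $Y$ such that for every $j<32$, every sphere in $B(z,R)$ has
a side strictly between $B_j$ and $B_{j+1}$.}

Let $t$ be the first time at which $z_t\not\subset B(z,K_d)$. Let
$e\in z_t$ be as in Corollary~\ref{ball}, and fix a parent map $\varphi_0$
from $e$ to $z$. Each step in the surgery sequence of $e$ increases the
total number of copies. After $(3g-3)n$ steps, some sphere therefore has at
least $n+1$ parallel copies. By the choice of $L$, the sequence has not yet
terminated and this sphere has a lift crossing $Y$. Lemma~\ref{order} maps
the copies of this lift to sides $Z_0\subsetneq\dots\subsetneq Z_n$ of
lifts of $e$ which cross $Y$. Put $B_j=\varphi_0(Z_{2dj})$.

A sphere in $B(z,R)$ is a vertex $x^i$ of a path as in
Corollary~\ref{ball}. For $l\geq1$ choose a parent map $\varphi_l$ from
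$e\in x^l_u$ to $x^l$. With $a=2dj$, Lemma~\ref{order} gives
\[\varphi_0(Z_a)\subsetneq\varphi_1(Z_{a+1})\subsetneq\dots\subsetneq
\varphi_i(Z_{a+i})\subsetneq\varphi_{i-1}(Z_{a+i+1})\subsetneq\dots
\subsetneq\varphi_0(Z_{a+2i}).\]
For $i\geq1$ the side $\varphi_i(Z_{a+i})$ is as required. For $i=0$ take
$\varphi_0(Z_{a+1})$.

\smallskip\noindent
\emph{Step 2. If a geodesic $[w,y]$ passes within distance $\delta$ of $z$,
then for every $j<16$ the sphere $w$ has a side $Z$ with
$B_{2j}\subset Z\subset B_{2j+2}$.}

This is a form of bounded cancellation \cite{Co87}. By
Lemma~\ref{geodesic}, some system $w_s$ is contained in $B(z,R)$. Let $m$
be the total number of copies at this time, so that $T_s\to T_0$ is a
composition of $m-1$ folds. Put $B=B_{2j}$ and
$B'=\partial F\setminus B_{2j+2}$. Both sets are split by $Y$, so any edge
which separates $B$ from $B'$ crosses $Y$. In $T_s$ these edges form a
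segment, which has at least $2m$ edges by Step~1.

Each fold is injective on such a segment, as in Lemma~\ref{order}. Suppose
that an edge $X'$ of the segment, other than the first and the last, is
folded with $X''$. Then $X''$ branches off at an interior vertex of the
segment. So the side of $X''$ facing away from $X'$ misses $B\cup B'$.
The partitions defined by $X'$ and by its image differ only on this side,
hence the image still separates $B$ from $B'$. Thus a fold reduces the
number of separating edges by at most two, and one remains in $T_0$.

\smallskip\noindent
\emph{Step 3.} Apply Step~2 to $w=o$. We get sides $O_j$ of $o$ with
$B_{2j}\subset O_j\subset B_{2j+2}$. The corresponding edges of $T_o$ cross
$Y$ and lie in this order on a path. Let $p_i$ be the subpath from the edge
of $O_{4i}$ to the edge of $O_{4i+2}$. These four subpaths are
edge-disjoint.

If $p_i\subset\tau(W)$ for a lift $W$ of $w$, then $W$ splits both $O_{4i}$
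and $\partial F\setminus O_{4i+2}$. So $W$ crosses any lift which has a
side between $B_{8i+2}$ and $B_{8i+4}$. Lifts of $w$ do not cross each
other. By Step~2, no geodesic $[w,y]$ passes within distance $\delta$ of
$z$. As triangles are $\delta$-slim, every geodesic $[o,w]$ does.
\end{proof}

\section{Critical disks}\label{critical}

In this section we fix an $F$-invariant set of unoriented embedded edge
paths in $T_o$, called \emph{high}. We require that a path with a high
subpath is high. A sphere is \emph{large} if it contains a path with four
edge-disjoint high subpaths.

Let $C$ be a side of an edge $E$ of $T_o$, and let $f:C\to\mathbb Z/2$ be
locally constant. Consider a path which begins with $E$ and heads into $C$.
Its last edge has a forward side $C'\subset C$, where $C'=C$ if the path is
just $E$. We call the path a \emph{root path} of $f$ if $f$ is not constant
on $C'$. The function $f$ is \emph{low} if none of its root paths is high.

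\emph{A root path of a sum is a root path of one of the summands.} Hence
the low functions form a vector space, which contains the constants.
Moreover, two functions whose difference is low have the same high root
paths. Let $V^\pm$ be the space of locally constant functions on $O^\pm$
modulo low functions, and put
\[V=V^+\oplus V^-.\]

Let $x$ be in normal form. A \emph{disk of $x$} is a disk $u\subset x$
bounded by a circle of $x\cap o$. Lift it to a lift $X$ of $x$ so that its
boundary lies in $O$. It then lies on one side of $O$, say on that of
$O^+$. We associate to $u$ the restriction to $O^+$ of the characteristic
function of a side of $X$. This defines the \emph{class} $[u]\in V$. The
root paths of this function are the paths in $\tau(X)$ which begin with $O$
and head into $O^+$. Their union is the \emph{trace} $\tau(u)$.

The disk is \emph{low} if its function is. Subdisks of low disks are low.
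A disk is \emph{critical} if it is not low but all its proper subdisks
are. This only depends on its function. A large sphere has a disk which is
not low, and so it has a critical disk.

\begin{lemma}\label{small}
\begin{enumerate}
\item The trace of a low or critical disk contains no path with two
edge-disjoint high subpaths.
\item A large sphere is not the union of two disks which are low or
critical.
\item If both children of $x$ are large, then the class of any critical
disk of $x$ is the class of a critical disk of one of the children.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u$ be low or critical. A root path with its first edge removed is not
high. A path in $\tau(u)$ through the edge $O$ is a root path, so all its
high subpaths contain $O$. Any other path in $\tau(u)$ consists of at most
two non-high paths joined at a vertex, and its high subpaths contain both
edges at this vertex. This shows (1).

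If $x$ is the union of two such disks, then a path in its trace is the
concatenation of two paths to which (1) applies. This shows (2).

For (3), let $u$ be critical, with lift in $X$ on the side of $O^+$, and
let $E$ be the edge at which $X$ is cut. If $E$ belongs to $\tau(u)$, then
the trace of one of $X',X''$ is contained in $\tau(u)$, contradicting (1).
So $E$ lies on the other side of $O$. Then one of the two, say $X'$,
induces the same partition of $O^+$ as $X$. By (1) its trace is not
contained in $\tau(u)$, so it splits $O^-$ as well. Thus $X'$ crosses $O$
and has a disk with the same function as $u$.
\end{proof}

The following estimate is the source of the bound in
Theorem~\ref{relative}. It is similar in spirit to the index bound of
Gaboriau and Levitt \cite{GaL95}.

\begin{proposition}\label{count}
Let $\Delta$ be a system of large spheres in $\SG(\A)$. The classes of the
critical disks of the spheres in $\Delta$ span a subspace of $V$ of
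dimension at most $2h+k-2$.
\end{proposition}
\begin{proof}
Put $\Delta$ in normal form. By Lemma~\ref{small}(2), any two disks which
are low or critical are nested or disjoint, and a circle bounds at most one
of them. Let $u_1,\dots,u_m$ be critical disks with linearly independent
classes. They are pairwise disjoint.

Surger $o$ along all low disks, beginning with the smallest. The result is
a union $o'$ of disjoint embedded spheres, some of which may be
inessential. Each $u_j$ meets $o'$ only in its boundary. On either side of
each component of $o'$, take a parallel copy and surger it successively
along those $u_j$ which issue from that side. The surgery along $u_j$
sweeps out a three-holed $3$-sphere $P_j$, and we may take the $P_j$ to be
disjoint. We claim that every boundary sphere $S$ of $P_j$ is essential.

Up to a small perturbation, a lift of $S$ consists of a planar region
$\Omega\subset O$ and of disks $v_1,\dots,v_l$ capping off its boundary
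circles. Each $v_i$ is the lift of a low disk or of one of
$u_1,\dots,u_m$. Moreover, either $u_j$ is one of the caps, or its boundary
lies in the interior of $\Omega$. Let $X_i$ be the lift of a sphere of
$\Delta$ which contains $v_i$, and let $Z_i$ be its side facing away from
$\Omega$. The $X_i$ are distinct and disjoint, so the $Z_i$ are pairwise
disjoint. Call $i$ positive if $v_i$ lies on the side of $O^+$, and
negative otherwise. The sets of ends on the two sides of the lift of $S$
are
\begin{equation}\label{sides}
\Bigl(O^+\setminus\bigcup_iZ_i\Bigr)\cup\bigcup_{i\ {\rm negative}}Z_i
\qquad\text{and}\qquad
\Bigl(O^-\setminus\bigcup_iZ_i\Bigr)\cup\bigcup_{i\ {\rm positive}}Z_i .
\end{equation}

Suppose that $S$ is inessential. Then one of these sets is empty, say the
first. So all $i$ are positive and the sets $Z_i\cap O^+$ partition $O^+$.
This gives $\sum_i[v_i]=0$. By linear independence, none of
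$u_1,\dots,u_m$ is a cap. Hence all caps are low, and the boundary of $u_j$
lies in the interior of $\Omega$. The lift $X$ of a sphere of $\Delta$
through this circle is disjoint from the $X_i$ and meets $\Omega$, so it
splits no $Z_i$. The restriction to $O^+$ of the characteristic function of
a side of $X$ is therefore a sum of functions of caps, and it is low. Thus
the boundary of $u_j$ also bounds a low disk. This contradiction proves the
claim.

Consider now the graph of groups dual to the boundary spheres of
$P_1,\dots,P_m$. Each $P_j$ is a vertex with trivial group which
contributes $1$ to \eqref{euler}. The spheres of $\Delta$ and the sphere
$o$ lie in $\SG(\A)$, so \eqref{sides} shows that every $A_i$ is conjugate
into a vertex group. If a vertex group contains conjugates of $A_i$ for all
$i$ in a set $I\neq\emptyset$, then abelianization shows that its rank is
at least $\sum_{i\in I}\rk A_i$. So this vertex contributes at least
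$\sum_{i\in I}(2\rk A_i-1)$. Altogether,
\[m\leq2g-2-\sum_{i=1}^k(2\rk A_i-1)=2h+k-2.\qedhere\]
\end{proof}

\section{Asymptotic dimension of coarse quotients}\label{upper}

Let $\pi:\G\to\Q$ be a coarse quotient. We may assume that $\Q$ is
unbounded. For spheres $x,y\in\G$ put $\|x\|=d(\pi o,\pi x)$, and let
$(x|y)$ be the Gromov product of $\pi x,\pi y$ based at $\pi o$. By the
definition of a coarse quotient, there is a number $c_0\geq1$ such that
$\pi$ is $c_0$-Lipschitz and the following holds.
\begin{enumerate}
\item[(Q1)] $(x|y)\geq\min\{(x|w),(w|y)\}-c_0$.
\item[(Q2)] If $z$ is within distance $\delta+\kappa$ of a geodesic
$[o,x]$, then $\|x\|\geq(z|x)\geq\|z\|-c_0$. By Lemma~\ref{geodesic}, this
applies to all $z\in D(x)$.
\item[(Q3)] If $z\in[o,x]$ is within distance $\delta+1$ of both $[o,w]$
and $[x,w]$, then $\|z\|\geq(x|w)-c_0$.
\end{enumerate}

For $\rho\leq\|x\|$ define the \emph{core}
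\[\C_\rho(x)=\bigcap\,\{D(w)\mid (w|x)\geq\rho\}.\]
It is a subset of $D(x)$ which contains all descendants of its elements,
and it increases with $\rho$. By (Q1),
\begin{equation}\label{interleave}
\C_{\rho-c_0}(y)\subset\C_\rho(x)\quad\text{if }(x|y)\geq\rho .
\end{equation}

\begin{lemma}\label{core}
There is a number $c_1$ such that for $c_1\leq\rho\leq\|x\|$, the core
$\C_\rho(x)$ contains a sphere $e$ with $\|e\|\geq\rho-c_1$.
\end{lemma}
\begin{proof}
Let $z$ be the first vertex on $[o,x]$ with $\|z\|\geq\rho-c_0$. Let
$(w|x)\geq\rho$. Some vertex of $[o,x]$ is within distance $\delta+1$ of
both $[o,w]$ and $[x,w]$, and by (Q3) it does not precede $z$. So $z$ is
within distance $2\delta+1$ of $[o,w]$. By Lemma~\ref{geodesic}, $w$ has a
descendant in $B(z,R)$, where $R=2\delta+1+\kappa$.

Let $d=(6g-6)R$. If $\rho$ exceeds a suitable constant, the surgery
sequence of $z$ leaves $B(z,K_d)$. Corollary~\ref{ball} then yields a
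sphere within distance $K_d+1$ of $z$ which is a descendant of every sphere
in $B(z,R)$.
\end{proof}

The second half of the proof of the next lemma follows the idea of
Buyalo's bound for the asymptotic dimension in terms of the capacity
dimension of the boundary \cite{Bu06}.

\begin{lemma}\label{criterion}
Let $N\geq1$ and $c>0$. Suppose that for every $r\geq0$ there is an
inclusion preserving map $\lambda_r$, defined on sets of spheres, with the
following properties.
\begin{enumerate}
\item[(a)] For each $x$, the set $\lambda_r(\C_\rho(x))$ takes at most $N$
values for $r+c\leq\rho\leq\|x\|$.
\item[(b)] If $r+c\leq\rho\leq\min\{\|x\|,\|y\|\}$ and
$\lambda_r(\C_\rho(x))=\lambda_r(\C_\rho(y))$, then $(x|y)\geq r-c$.
\end{enumerate}
Then $\asdim(\Q)\leq N$.
\end{lemma}
\begin{proof}
Put $a=c+Nc_0$ and fix $r$. For $\|x\|\geq r+a$ and $0\leq j\leq N$ write
$\Lambda_j(x)=\lambda_r(\C_{r+c+jc_0}(x))$. By (a) there is a least
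$j\geq1$ with $\Lambda_{j-1}(x)=\Lambda_j(x)$. Call $j$ the \emph{colour}
and $\Lambda_j(x)$ the \emph{label} of $x$. If $x,y$ have colour $j$ and
$(x|y)\geq r+a$, then \eqref{interleave} gives
\[\Lambda_j(y)=\Lambda_{j-1}(y)\subset\Lambda_j(x).\]
By symmetry the labels agree. Let $\mathcal P_r$ be the partition of
$\{x\mid\|x\|\geq r+a\}$ by colour and label. A set whose pairwise Gromov
products are at least $r+a$ meets at most one member of each colour.
By (b), two points of the same member have Gromov product at least $r-c$.

Given $R>0$, put
\[\ell=a+c+2c_0+(2N+1)R,\qquad t_i=i\ell+a+R .\]
Choose a point $x_U$ in each $U\in\mathcal P_{i\ell}$. For $i\geq1$ let
$U^-$ be the member of $\mathcal P_{(i-1)\ell}$ containing $x_U$. We assign
a \emph{tag} to each sphere. All $x$ with $\|x\|<t_1$ get the same tag.
Otherwise let $t_i\leq\|x\|<t_{i+1}$, let $x\in U\in\mathcal P_{i\ell}$ and
let $j$ be the colour of $U$. The tag of $x$ is $(i,U)$ if
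$\|x\|\geq t_i+2jR$, and it is $(i-1,U^-)$ if not.

A sphere $x$ with tag $(i,U)$ satisfies $\|x\|<t_{i+2}$ and
$(x|x_U)\geq i\ell-c-c_0$. So the sets of spheres with a given tag have
uniformly bounded images in $\Q$. It remains to show that a set $S$ whose
image has diameter at most $R$ carries at most $N+1$ tags. This is clear if
$\|x\|<t_1$ on $S$.

Suppose that $t_i\leq\|x\|<t_{i+1}$ for all $x\in S$, where $i\geq1$. The
Gromov products in $S$ are at least $i\ell+a$, so $S$ meets at most one
member of $\mathcal P_{i\ell}$ of each colour. The thresholds $t_i+2jR$ are
$2R$ apart, so at most one of these members contributes two tags.

Otherwise the norms on $S$ straddle some $t_i$ with $i\geq1$. Apart from
the initial tag, each tag of a point $x\in S$ is then the member of
$\mathcal P_{(i-1)\ell}$ containing a point $\bar x$. Here $\bar x=x$ if
$\|x\|<t_i$, and $\bar x=x_U$ with $x\in U\in\mathcal P_{i\ell}$ if not.
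By (Q1), the pairwise Gromov products of the points $\bar x$ are at least
$i\ell-c-R-2c_0\geq(i-1)\ell+a$. So they lie in at most $N$ members.
\end{proof}

Taking $\G=\SG(\A)$ in the next theorem gives Theorem~\ref{relative}. The
case $k=0$, $h=g$ is the first part of Theorem~\ref{main}.

\begin{theorem}\label{general}
Let $\G$ be a connected hyperbolic full subgraph of $\SG(\A)$ which is
closed under surgery. Then $\asdim(\Q)\leq2h+k-2$ for every coarse quotient
$\Q$ of $\G$.
\end{theorem}
\begin{proof}
Let $r\geq0$. Call a path $p$ in $T_o$ \emph{high} if there is a vertex
$z\in\G$ with $\|z\|\geq r$ such that for each $w\in\G$ containing $p$,
every geodesic $[o,w]$ passes within distance $\delta$ of $z$. This notion
satisfies the requirements of Section~\ref{critical}. By
Proposition~\ref{paths}, every sphere $y$ with $\|y\|\geq r+c_0L$ is large.
By (Q1) and (Q2), two spheres which contain the same high path have Gromov
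product at least $r-2c_0$.

Put $r'=r+c_0L+2c_0$ and $c=c_0L+2c_0+c_1$. For a set $B$ of spheres, let
$\lambda_r(B)\subset V$ be the span of the classes of the critical disks of
all $e\in B$ with $\|e\|\geq r'$. We verify the assumptions of
Lemma~\ref{criterion}.

Let $r+c\leq\rho\leq\|x\|$. By Lemma~\ref{core}, $\C_\rho(x)$ contains a
sphere of norm at least $r'$. It is large, so
$\lambda_r(\C_\rho(x))\neq0$. Let $t$ be the last time at which $x_t$
contains a sphere of norm at least $r'$. For $s\leq t$, this sphere is a
descendant of a sphere in $x_s$. By (Q2), all spheres in $x_s$ have norm at
least $r'-2c_0$, so they are large. Lemma~\ref{small}(3) now shows that
$\lambda_r(\C_\rho(x))$ lies in the span of the classes of the critical
disks of the single system $x_t$. By Proposition~\ref{count},
\[1\leq\dim\lambda_r(\C_\rho(x))\leq2h+k-2 .\]
These subspaces increase with $\rho$, so (a) holds with $N=2h+k-2$.

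For (b), take a non-zero vector in
$\lambda_r(\C_\rho(x))=\lambda_r(\C_\rho(y))$. One of its two components
has a high root path $p$. This is a root path of a critical disk of a
descendant of $x$, so $x$ contains $p$. The same is true for $y$, and hence
$(x|y)\geq r-2c_0$.
\end{proof}

For the free factor graph we can count spheres instead of disks.

\begin{theorem}\label{factor}
For $g\geq3$ we have $\asdim(\FF)\leq2g-3$.
\end{theorem}
\begin{proof}
Let $\G=\SG$, and let $\pi:\SG\to\FF$ assign to a sphere one of its vertex
groups. This is a coarse quotient \cite{KR14}. There is a number $b$ such
that the spheres in which a given non-trivial element is elliptic have an
image of diameter at most $b$. Indeed, up to conjugacy they all have a
vertex group containing the smallest free factor which contains this
element.

Put $r'=r+5c_0+b$ and $c=5c_0+b+c_1$. Let $\lambda_r(B)$ be the set of all
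descendants of norm at most $r$ of those spheres in $B$ which have norm at
least $r'$. Property (b) is trivial for $r<c_0$. For $r\geq c_0$,
Lemma~\ref{core} shows that $\lambda_r(\C_\rho(x))$ contains a sphere of
norm at least $r-c_0$, because norms change by at most $c_0$ in a surgery
step. If this sphere is also a descendant of $y$, then $(x|y)\geq r-3c_0$.

To show (a), let $t$ be the last time at which $x_t$ contains a sphere of
norm at least $r'$. As before, all spheres up to time $t$ have norm at
least $r'-2c_0$. Let $\Sigma^\rho\neq\emptyset$ consist of the spheres in
$x_t$ which descend from a sphere in $\C_\rho(x)$ of norm at least $r'$.
Then $\lambda_r(\C_\rho(x))$ is the set of descendants of $\Sigma^\rho$ of
norm at most $r$.

Follow the smallest of these systems, $\Sigma=\Sigma^{r+c}$, through the
sequence of $x$ until it first contains a sphere of norm less than
$r+3c_0$. Then continue up to the last time $u$ before it changes again.
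Such a change occurs, since the norms in $\Sigma_u$ are at least $r+2c_0$.
The next step thus replaces some $e\in\Sigma_u$ by $e',e''$. All spheres in
the sequence of $x$ up to time $u$ have norm greater than $r$. So
$\lambda_r(\C_\rho(x))$ is the set of descendants of norm at most $r$ of
the system
\[\Delta^\rho=\Sigma^\rho_u\cup\{e',e''\}.\]

An element which is elliptic in the dual tree of $\Sigma_u$ is elliptic in
that of $\Sigma$, because folds are equivariant. The norm has dropped by
more than $b$ between these two systems, so the element is trivial. Hence
the complementary components of $\Delta^\rho$ are simply connected. One of
them is the three-holed sphere bounded by $e,e',e''$. It is not the only
one, as it has an odd number of boundary spheres. So the dual graph of
$\Delta^\rho$ has rank $g$ and at least two vertices, and
\[g+1\leq|\Delta^\rho|\leq3g-3 .\]
The systems $\Delta^\rho$ increase with $\rho$, so (a) holds with $N=2g-3$.
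\end{proof}

\section{The lower bound}\label{lower}

Let $S$ be a compact orientable surface with non-empty boundary, and write
$H=S\times[0,1]$. An essential arc $\alpha\subset S$ determines a sphere,
the double of $\alpha\times[0,1]$. Its sides are intervals for the cyclic
order which $S$ induces on $\partial F$. Two arcs which cannot be made
disjoint yield spheres with crossing lifts. So the arc graph $\AG$ of $S$
is a full subgraph of $\SG$. The children of one arc with respect to
another are the two arcs obtained by surgery along a terminal segment of
the second. Hence $\AG$ is closed under surgery, and so is the subgraph
$\AG_0$ of arcs with both endpoints on a fixed boundary component.

We use the following results.
\begin{enumerate}
\item $\AG$ is hyperbolic \cite{MS13}, and there is a coarse Lipschitz
retraction $q:\SG\to\AG$ \cite{BI18}.
\item The Gromov boundary of a coarse quotient of a hyperbolic graph embeds
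topologically into the boundary of that graph (Theorem~3.2 of
\cite{DT17}).
\item If $S$ is planar with $k+1\geq4$ boundary components, then
$\partial\AG$ contains a compact set of dimension $k-3$. Indeed, it
contains the ending lamination space, which by Gabai's theorem \cite{Ga14}
is the N\"obeling space of this dimension. See Section~2.1 of \cite{Ko24}.
\item If $X$ is a hyperbolic geodesic space and $Z\subset\partial X$ is
compact and non-empty, then $\asdim(X)\geq\dim Z+1$ (Section~2.1 of
\cite{Ko24}).
\end{enumerate}
The argument below adapts Kopreski's lower bound for arc graphs
\cite{Ko24}.

\begin{proof}[Proof of Theorem~\ref{exact}]
By Theorem~\ref{relative} it suffices to show that
$\asdim(\SG(\A))\geq k-2$ for $k\geq3$.

Assume first that the $A_i$ are cyclic. Let $S$ be planar with $k+1$
boundary components, $k$ of which represent the $A_i$. Define $\AG_0$ using
the remaining one, so that $\AG_0\subset\SG(\A)$. For $x,o\in\AG_0$ the set
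$D(x)$ lies in $\AG_0$. By Lemma~\ref{geodesic} it is uniformly Hausdorff
close to a geodesic from $o$ to $x$, both in $\SG(\A)$ and in $\AG$. Thus
$\AG_0$ is quasi-convex in $\SG(\A)$, and a bounded neighborhood
$\mathcal N$ of it is a quasi-isometrically embedded hyperbolic subgraph.
Moreover, $q$ maps geodesics in $\mathcal N$ uniformly close to geodesics
in $\AG$. Every arc is within bounded distance of $\AG_0$, so
$q:\mathcal N\to\AG$ is a coarse quotient. Now (2), (3) and (4) give
$\asdim(\SG(\A))\geq\asdim(\mathcal N)\geq k-2$.

In general, choose a primitive element $a_i\in A_i$ and let
$F'=\langle a_1\rangle*\cdots*\langle a_k\rangle$. A free splitting of $F'$
in which the $a_i$ are elliptic extends to a free splitting of $F$ relative
to $\A$ by enlarging the vertex groups. Conversely, in a free splitting of
$F$ relative to $\A$ the element $a_i$ has the same unique fixed point as
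$A_i$. As the $A_i$ generate $F$, the group $F'$ has no fixed point, and
its minimal subtree is a free splitting of $F'$. Both operations preserve
compatibility, and the second undoes the first. So the relative sphere
graph of $F'$ is a coarse Lipschitz retract of $\SG(\A)$, and the cyclic
case applies.
\end{proof}

\begin{remark}
For a planar surface with $g+1$ boundary components, (1), (3) and (4) give
the bound $\asdim(\SG)\geq g-2$ stated in the introduction.
\end{remark}

\begin{remark}
Let $S$ have genus $\gamma$ and $b\geq1$ boundary components, with
$3\gamma+b\geq5$. The graph $\AG_0$ is hyperbolic, and the curve graph is a
coarse quotient of it \cite{MS13}. Theorem~\ref{general} applies to
$\AG_0$ with $h=2\gamma$ and $k=b-1$. It gives back precisely the bound
$4\gamma+b-3$ of \cite{BB19}.
\end{remark}

\end{document}
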